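# Strongly regular graphs with smallest eigenvalue −3: all parameter sets but one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no strongly regular graph with parameters (69,20,7,5), the smallest open case of the existence problem. We also exclude ten further open parameter sets. With earlier work, this determines the parameters of all strongly regular graphs with smallest eigenvalue −3, except that (189,60,27,15) remains undecided. The proofs use shadows of unimodular lattices and need no computer.

## 1. Introduction

Seidel [Se] classified the strongly regular graphs with smallest eigenvalue −2. For smallest eigenvalue −3, Neumaier [Ne] showed that a primitive graph has the parameters of a Latin square graph ($\mu=6$), the parameters of the block graph of a Steiner triple system ($\mu=9$), or one of finitely many other parameter sets.

The exceptional sets have mostly been attacked one at a time. Up to complementation, the known exclusions include:

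- (49,16,3,6), (57,14,1,4), (76,21,2,7), (76,30,8,14) and (96,38,10,18); see [BVM];
- (75,32,10,16) and (95,40,12,20), by Azarija and Marc [AM1, AM2];
- (1911,270,105,27), by Koolen and Gebremichel [KG];
- (85,14,3,2), by Shpectorov and Zhao [SZ].

Koolen and Gebremichel listed the twelve open sets with $v>276$. Using semidefinite programming, Liao and Yu [LY] excluded four of them, and Liao, Wang, Yu and Cai [LWYC] excluded six more. To my knowledge, the remaining two, and the ten open sets with $v\le276$ in the tables of [BVM], were undecided. We settle eleven of these twelve.

**Theorem.** *There is no strongly regular graph with any of the parameters in the first column below.*

| $(v,k,\lambda,\mu)$ | $n$ | $f$ | $\kappa$ | $\theta$ | $c^2$ |
|---|---|---|---|---|---|
| (69,20,7,5) | 8 | 23 | 23 | 13 | 3 |
| (99,42,21,15) | 12 | 21 | 45 | 15 | 11/5 |
| (105,52,29,22) | 13 | 20 | 55 | 11 | 21/11 |
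| (154,81,48,36) | 18 | 21 | 84 | 12 | 11/6 |
| (162,69,36,24) | 18 | 23 | 72 | 24 | 9/4 |
| (196,81,42,27) | 21 | 24 | 84 | 30 | 7/3 |
| (225,96,51,33) | 24 | 24 | 99 | 33 | 25/11 |
| (232,77,36,20) | 22 | 28 | 80 | 40 | 29/10 |
| (261,84,39,21) | 24 | 29 | 87 | 45 | 3 |
| (288,105,52,30) | 28 | 27 | 108 | 48 | 8/3 |
| (300,117,60,36) | 30 | 26 | 120 | 48 | 5/2 |

The other columns are defined in Section 2. Combining the theorem with [BVM, SZ, KG, LY, LWYC], parts of which are computer-assisted, gives the following.

**Corollary.** *A primitive strongly regular graph with smallest eigenvalue −3 and $\mu\notin\{6,9\}$ has at most 276 vertices. Its parameters are those of a known graph, or (189,60,27,15).*

I have not been able to decide that last case.

We embed the lattice with Gram matrix $A+3I$ in an odd unimodular lattice. Strong regularity leaves few possibilities for short vectors in that lattice and its shadow. Theta series prescribe the second moments of those vectors, and the two constraints conflict.

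Lattices have been used in related nonexistence proofs for tight designs [BMV], for the parameters (266,45,0,9) [Ak], and for equiangular lines [DLY, GPZ]. The theta series technique comes from Conway and Sloane [CS2] and Bacher and Venkov [BV].

## 2. The lattice of the graph

Suppose a graph in the table exists. Its eigenvalues are $k$, $n-3$ with multiplicity $f$, and $-3$. Put
$$\kappa=k+3=\mu+3n-6,\qquad \theta=\kappa-2\mu.$$
We write $z^2=(z,z)$ and call it the *norm*. A *root* is a lattice vector of norm 2.

The matrix $G=A+3I$ is positive semidefinite of rank $f+1$, and $G^2=nG+\mu J$. Identify the vertices $x$ with vectors having Gram matrix $G$. They span a space $E$ of dimension $f+1$ and generate an integral lattice $L$. The vertices of a clique are linearly independent.

The vector $c=\kappa^{-1}\sum x$ satisfies $(c,x)=1$ and $c^2=v/\kappa$. For $z$ in any Euclidean space containing $E$, let $z_0$ be its projection to $E\cap c^\perp$, and put
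$$t=(z,c),\qquad \sigma=\sum_x(z,x)^2,\qquad \delta=\sum_x\binom{(z,x)}2=\frac{\sigma-\kappa t}2 .$$
For $z\in E$, the equation for $G^2$ gives
$$\sum_x(z,x)x=nz+\mu tc,\qquad \sigma=nz^2+\mu t^2.\tag{1}$$
In particular,
$$\kappa c,\ \mu c\in L,\qquad\text{and}\qquad nz+\mu tc\in L\ \text{ for } z\in L^*.\tag{2}$$

The numbers $(z,x)$ are the *values* of $z$. If they are integers, then $\kappa t,\mu t\in\mathbb Z$ and $\delta\ge0$. In that case $\delta=0$ exactly when $z$ is *binary*, meaning that all values are 0 or 1.

**Lemma 1.** *Let $z$ have integer values, with $\sigma>0$ and $t\ge0$.*

*(a) If $\theta t\le n-1$, then $z$ is binary or $\sigma\ge2n-4+\theta t$. The latter inequality is equivalent to $\delta\ge n-2-\mu t$.*

*(b) If $\sigma<4n-6-\theta t$, then all values lie in $\{0,\pm1\}$.*

*Now suppose all values lie in $\{0,\pm1\}$, and let $P^\pm$ be the set of vertices with value $\pm1$. Let $H$ be the graph on $P^+\cup P^-$ that joins nonadjacent vertices of equal sign and adjacent vertices of opposite sign.*

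*(c) Vertices of $P^\pm$ have degree $d_\pm=|P^\pm|+2-n\mp\mu t$ in $H$. If $z$ is binary, then $d_+=(n-2)(3t-1)$. So $t\ge1/3$, and equality gives a clique of size $\kappa/3$.*

*(d) If $c^2\ge2$, then $f\ge\sum_{x\in H}4/(4+\deg_Hx)$.*

*Proof.* By (1), $\delta(z+x)=\delta(z)+n(z,x)+\mu t+3$. This is nonnegative, and it is at least 1 when $(z,x)=-1$, since then $(z+x,x)=2$. So a value $-1$ forces $\sigma\ge2n-4+\theta t$, and a value $\le-2$ forces $\sigma\ge4n-6+\theta t$. Applying this also to $-z$ proves (a) and (b). For (c), take the inner product of the first identity in (1) with a vertex.

For (d), consider the form $u^2-\frac12(u,z)^2-\frac12(u,c)^2$ on $E$. It is nonpositive at $c$, so it has at most $f$ positive eigenvalues. Its Gram matrix on the vectors $(z,x)x$, for $x\in H$, is $2I-A_H$.

Let $D$ be diagonal with entries $1/(4+\deg_Hx)$, and put $M=D^{1/2}(2I-A_H)D^{1/2}$. Then $\operatorname{tr}M=2\operatorname{tr}D$, and the AM–GM inequality gives $\operatorname{tr}M^2\le\operatorname{tr}D$. By Cauchy–Schwarz, $M$ has at least $4\operatorname{tr}D$ positive eigenvalues. ∎

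**Lemma 2.** *If $v\ge162$, every integer-valued $z$ with $t\ge0$ and $\sigma\le2n$ is binary.*

*Proof.* These seven parameter sets satisfy
$$c^2\ge2,\qquad 2n\mu>3\kappa,\qquad 12\mu\le\theta(n-6),\qquad 4n>3f.$$
Since $t\le2n/\kappa$, Lemma 1(b) applies. Suppose $P^-\ne\emptyset$, and put $a=4+d_+$ and $b=4+d_-$. Then $a-b=\theta t$ and $a+b=\sigma-2n+12\le12$. Lemma 1(d) gives
$$f\ge8+4\,\frac{(n-6)(a+b)-(\mu/\theta)(a-b)^2}{ab}\ge8+\frac{n-6}{3}\cdot\frac{(a+b)^2-(a-b)^2}{ab}=\frac{4n}3,$$
a contradiction. ∎

## 3. Unimodular lattices

All lattices are positive definite, and $\langle a,b,\dots\rangle$ denotes a diagonal lattice.

### Embeddings

We use the following standard facts [MH, Ch. IV].

The discriminant form of an integral lattice has a *class* in the sum of the Witt groups of the fields $\mathbb F_p$. The class is additive and is unchanged on passing to an integral overlattice. Its $p$-part vanishes exactly when some integral overlattice has determinant prime to $p$. The whole class vanishes exactly when there is a unimodular overlattice.

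The Witt group of $\mathbb F_2$ is $\mathbb Z/2$. For $p\equiv3\pmod4$ it is $\mathbb Z/4$, generated by the class of $\langle p\rangle$. For $p\equiv1\pmod4$ it is $(\mathbb Z/2)^2$. Thus the eight classes supported at 2 and 3 are represented by
$$\mathcal W=\{0,\ \langle2\rangle,\ \langle3\rangle,\ \langle6\rangle,\ \langle2,3\rangle,\ \langle3,3\rangle,\ A_2,\ \langle2,3,3\rangle\}.$$
None of their duals contains a vector of norm 1.

We also use three further facts. Unimodular lattices of equal rank are rationally isometric. The maximal even lattices in a rational space form one genus [OM, §91]. Every integral lattice of rank $d$ embeds in a unimodular lattice of rank at most $d+3$ [CS1].

A lattice vector $g$ is *characteristic* if $(g,z)\equiv z^2\pmod2$ for all lattice vectors $z$.

**Lemma 3.** *Let $\Lambda_0\supseteq L$ be integral. Let $g\in\Lambda_0$ be characteristic, with $(g,x)=1$ for all vertices, and let $g^2=p$ be an odd prime not dividing $\det\Lambda_0$. Suppose $\Lambda_0$ is rationally isometric to $K_0\perp\langle p\rangle$, where $K_0$ is maximal even.*

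*Then $\Lambda_0$ has an integral overlattice $\Lambda$ in which $g$ is characteristic, such that $\Lambda^*/\Lambda$, with the form $z^2-(z,g)\bmod2$, is the prime-to-$p$ part of the discriminant form of $K_0$.*

*Proof.* Fix a vertex $x$. The lattice $M=\Lambda_0\cap g^\perp$ is even of determinant $p\det\Lambda_0$, and $\Lambda_0=M+\mathbb Zx$. Let $K\supseteq M$ be maximal even. By Witt cancellation it lies in the genus of $K_0$.

The index $[K:M]$ is prime to $p$ and $px-g\in M$, so $(K,x)\subseteq\mathbb Z$. Take $\Lambda=K+\mathbb Zx$, which has determinant $(\det K)/p$. Choosing representatives orthogonal to $g$ embeds $\Lambda^*/\Lambda$ in $K^*/K$. ∎

### Moment identities

The *shadow* of a unimodular lattice $U$ of rank $N$ is
$$\mathrm{Sh}=\{s:(s,z)\equiv z^2/2\pmod 1\text{ for all }z\in U\}.$$
It is a coset of $U$, consisting of the halves of the characteristic vectors. Its norms are congruent to $N/4$ modulo 2.

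Let $R$ and $U_3$ be the sets of vectors in $U$ of norms 2 and 3. Let $S$ and $S^\circ$ be the sets of shadow vectors of norms $(N-16)/4$ and $(N-24)/4$. For a finite set $X$, put $Q_X(u)=\sum_{z\in X}(z,u)^2$. In an identity of quadratic forms, a scalar $a$ stands for the form $au^2$.

**Lemma 4.** *Let $23\le N\le33$. Suppose $U$ has no vector of norm 1 and no shadow vector of norm $(N-32)/4$. Put $h_N=4(N^2-69N+1208)$. Then*
$$|S|=2^{N-24}\bigl(|R|+2N(N-23)\bigr)+(N-72)|S^\circ|,\tag{3}$$
$$Q_S+2^{N-23}Q_R+(48-N)Q_{S^\circ}=\tfrac14|S|-2^{N-21}(N-23)+\tfrac14(56-N)|S^\circ|,\tag{4}$$
$$Q_{U_3}+(72-2N)Q_R-2^{35-N}Q_{S^\circ}=h_N+2|R|-2^{33-N}|S^\circ|.\tag{5}$$

*Proof.* Let $\vartheta_2,\vartheta_3,\vartheta_4$ be the Jacobi series, with $\vartheta_3=\sum q^{m^2}$. Put
$$\Delta=\tfrac1{16}\vartheta_2^4\vartheta_4^4=q-8q^2+28q^3-\cdots,\qquad \Delta'=-\tfrac1{16}\vartheta_3^4\vartheta_4^4=-\tfrac1{16}(1-16q^2+\cdots).$$
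Let $P$ be a harmonic quadratic form. Hecke's theorem and the shadow transformation [CS2, BV, Pa] give constants $a_j,b_j$, for $0\le j\le N/8$, such that
$$\sum_Uq^{z^2}=\sum_j a_j\vartheta_3^{N-8j}\Delta^j,\qquad \sum_UP(z)q^{z^2}=(\vartheta_4^4-\vartheta_2^4)\sum_j b_j\vartheta_3^{N-8j}\Delta^j,$$
$$\sum_{\mathrm{Sh}}q^{s^2}=\sum_j a_j\vartheta_2^{N-8j}\Delta'^j,\qquad \sum_{\mathrm{Sh}}P(s)q^{s^2}=-(\vartheta_3^4+\vartheta_4^4)\sum_j b_j\vartheta_2^{N-8j}\Delta'^j.$$
Coefficients with $j>N/8$ are read as zero. The hypotheses give $a_0=1$, $a_1=-2N$ and $a_4=b_0=b_1=b_4=0$. Comparing further coefficients gives
$$a_2=|R|+2N(N-23),\qquad b_2=\sum_RP,\qquad a_3=-2^{36-N}|S^\circ|,\qquad b_3=2^{35-N}\sum_{S^\circ}P.$$
It also gives (3), together with
$$\sum_SP=-2^{N-23}b_2+(N-48)\sum_{S^\circ}P,$$
$$|U_3|=\tfrac13Nh_N+2(N-24)|R|+a_3,\qquad \sum_{U_3}P=(2N-72)b_2+b_3.$$
Taking $P(z)=(z,u)^2-z^2u^2/N$ yields (4) and (5). ∎

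For $N=26,\dots,33$, the values of $h_N$ are $360,296,240,192,152,120,96,80$.

**Conventions.** In each case we choose an integral lattice $L_1\supseteq L$, a lattice $W$ of rank $\ell$, and a unimodular overlattice $U$ of $L_1\perp W$. We write $z=z'+z''$ for the corresponding orthogonal decomposition. If $s\in\mathrm{Sh}$, its values lie in $\frac12+\mathbb Z$. So $c/2-s$ is integer-valued, and
$$\varepsilon(s):=\delta(c/2-s)=\tfrac12\bigl(\sigma(s)-v/4\bigr)\in\mathbb Z_{\ge0}.\tag{6}$$

## 4. The case v = 69

By (2), $c\in L$ and $8L^*\subseteq L$. So we may take $L_1=L$ and $W=0$ or $\langle2\rangle$.

Let $0\ne z\in L^*$. If $t=0$, Lemma 1 gives $z^2\ge3/2$. If $t=1$, then $\delta=4z^2-9\ge0$. After changing signs and adding multiples of $c$, we find that
$$z_0^2\ge\tfrac{23}{12}\ \text{ if }3\nmid t,\qquad z_0=0\text{ or }z_0^2\ge\tfrac32\ \text{ if }3\mid t.\tag{7}$$
Hence $U$ has no vector of norm 1, its roots have $t=0$, the set $S^\circ$ is empty, and vectors in $S$ have $|t|\in\{\frac12,\frac32\}$.

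### The case W = 0

Here $N=24$, and (7) forces $|t|=\frac12$ on $S$. Evaluating (4) at $c$ gives $|S|=48$. Then (3) gives $R=\emptyset$, and (4) becomes $Q_S=4$. Thus $S=\{\pm s_1,\dots,\pm s_{24}\}$ with the $s_i$ orthogonal. Choose signs so that $t(s_i)=-\frac12$.

The even sublattice of $U$ and $s_1$ generate an even unimodular lattice whose roots are exactly the $\pm s_i$. Its glue code is therefore the binary Golay code.

Since $\sigma(s_i)=69/4$, all values of $s_i$ are $\pm\frac12$. Put $B_x=\{i:(x,s_i)=\frac12\}$. Then $x-c=\frac12\sum_{i\in B_x}s_i$ has norm 4, so $B_x$ is an octad. Distinct octads $B_x,B_{x'}$ meet in $2+2(x,x')>0$ points, and each point lies in 23 of them.

Brouwer and Calderbank [BC] proved that no 69 pairwise intersecting octads form a 1-design. This excludes $W=0$.

### The case W = ⟨2⟩

Write $W=\mathbb Zw$. The lattice $K_0=A_2\perp E_7^3$ is maximal even, and $K_0\perp\langle3,2\rangle$ has class zero. So Lemma 3 applies with $g=c$. We obtain $\Lambda\supseteq L$ whose discriminant group is generated by three orthogonal cosets $\gamma_1,\gamma_2,\gamma_3$ of order 2. On each of them, $z^2-t\equiv\frac32\pmod2$.

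**Step 1: moments.** Let $R_0$ be the set of roots of $\Lambda$, and put
$$Y_i=\{y\in\gamma_i:t=0,\ y^2=\tfrac32\},\qquad Z_i=\{z\in\gamma_i:t=1,\ z^2=\tfrac52\}.$$
For $\{i,j,k\}=\{1,2,3\}$, the lattice $U^{(i)}$ generated by $\Lambda$, $w$, $\gamma_i+w/2$ and $\gamma_j+\gamma_k$ is unimodular of rank 25. Its shadow is $c/2+\gamma_j+U^{(i)}$. By (7), for this lattice
$$R=\{\pm w\}\cup R_0\cup(Y_i\pm\tfrac w2),\qquad S=\pm\bigl(\tfrac c2+(Y_j\cup Y_k)\bigr)\cup\pm\bigl(\tfrac c2-(Z_j\cup Z_k)\bigr).$$
Lemma 4 reads $|S|=2|R|+200$ and $Q_S+4Q_R=|S|/4-32$. Evaluating at $w$ and at $c$ gives
$$|S|=192+16|Y_i|=192+8(|Y_j|+|Y_k|).$$
Hence, for an integer $m$ independent of $i$,
$$|Y_i|=2m,\qquad |Z_i|=48+6m,\qquad |R_0|=12m-6.$$
In particular $m\ge1$.

The mixed terms between $c$ and $E\cap c^\perp$ give $\sum_{Z_j\cup Z_k}z_0=0$, so $\sum_{Z_i}z_0=0$ for each $i$. Solving the three identities on $E\cap c^\perp$ gives
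$$Q_{Z_i}=2m+4-Q_{R_0}+Q_{Y_i}-2Q_{Y_j}-2Q_{Y_k}.\tag{8}$$

**Step 2: m = 1.** By Lemma 1, each $y\in Y_i$ has values $0,\pm1$, and its sets $P^\pm$ are 6-cliques with no edges between them.

If $\tilde y\in Y_j$ with $j\ne i$, then $(y,\tilde y)$ is an integer, and (7) forces it to be 0. Thus $\sum_x(y,x)(\tilde y,x)=0$. The supports of $y$ and $\tilde y$ are disjoint. Otherwise, after a sign change, $P^+$ meets $\tilde P^+$. Then $P^+\cap\tilde P^-$ and $P^-\cap\tilde P^+$ are empty, and the sum is positive.

For a vertex $x$, let $\rho(x)$ and $m_i(x)$ count the vectors in $R_0$ and $Y_i$ with value 1 at $x$. Every $z\in Z_i$ has $\delta=1$, so exactly one of its values lies outside $\{0,1\}$, and that value is 2 or $-1$.

The vectors of $Z_i$ with value 2 at $x$ are the $m_i(x)$ vectors $x-y$. Those with value $-1$ at $x$ come in pairs $\{z,c-x-z\}$. Let $p_i(x)$ be the number of such pairs. Computing $\sum_{Z_i}\binom{(z,x)}2$ from (8) gives
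$$p_i(x)-m_i(x)=m-\tfrac12\rho(x)-m_1(x)-m_2(x)-m_3(x)=:\omega(x).$$
Some $m_i(x)$ is zero, so $\omega(x)\ge0$. On the other hand,
$$\sum_x\omega(x)=69m-4(12m-6)-36m=24-15m.$$
Thus $m=1$, and $\omega$ is the indicator function of a set $O$ of nine vertices.

**Step 3: triangles.** Write $Y_1=\{\pm y\}$ and $Z=Z_1$. Every $\alpha\in R_0$ is orthogonal to $y$, since otherwise $y\pm\alpha$ gives another element of $Y_1$.

By (7), $(z,y)=\pm\frac12$ on $Z$. This splits $Z$ into two *sides* $Z^\pm$. Let $\bar z$ be the projection of $z$ to $\{c,y\}^\perp$. It has norm 2. Distinct elements of $Z$ have inner product $\frac32$, $\frac12$ or $-\frac12$, and $\frac32$ can occur only within a side. So their projections have inner product in $\{1,0,-1\}$ within a side, and in $\{\frac13,-\frac23\}$ across sides.

By (8), $y$ is an eigenvector of $Q_Z$. Together with $\sum_Zz_0=0$, this shows that each side has 27 elements, whose projections sum to zero.

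Fix $z\in Z$, and let $a$ count the projections having inner product 1 with $\bar z$. Then $a+2$ projections have inner product $-1$ with it, nine have $-\frac23$, and eighteen have $\frac13$. So $Q_Z(\bar z)=12+2a$, while (8) gives $Q_Z(\bar z)\le12$. Hence $a=0$, the vector $\bar z$ is orthogonal to $R_0$ and all $Y_i$, and it is an eigenvector of $Q_Z$ with eigenvalue 6.

Call two elements of $Z$ *linked* if their inner product is $-\frac12$. Each element has two links on its own side and nine to the other side. No triangle of links meets both sides: its sum minus $c$ would lie in $Y_1$ and have inner product $\pm\frac12$ with $y$.

For linked $z_1,z_2$ on one side, we have $\sum_{z\in Z}(\bar z_1,\bar z)(\bar z_2,\bar z)=-6$. The opposite side contributes $-3$, and $z_1,z_2$ contribute $-4$. So they have a common link.

Each side is therefore a union of nine triangles. The projections in each triangle sum to zero. It follows that every element is linked to exactly one element of each triangle on the other side.

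**Step 4: a contradiction.** Each vertex $x$ with $(x,y)=1$ has $p_1(x)=1$ and gives a triangle $\{x-y,\ z,\ c-x-z\}$ in $Z^-$. This accounts for six triangles in $Z^-$, and likewise for six in $Z^+$.

The remaining elements form pairs $z_x^-\in Z^-$, $z_x^+\in Z^+$ with $z_x^-+z_x^+=c-x$, one pair for each $x\in O$. The remaining triangles partition $O$ into three *rows* (from $Z^-$) and three *columns* (from $Z^+$). They also give $\sum_Ox=3c$. This sum has norm 27, so $O$ is a coclique.

Write $x\to u$ if $z_x^-$ is linked to $z_u^+$. Note that $x\to x$. For distinct $x,u\in O$, the four inner products $(z_x^\pm,z_u^\pm)$ equal $\pm\frac12$ and sum to $(c-x,c-u)=1$. So exactly one of the following holds: $x,u$ share a row; they share a column; $x\to u$; or $u\to x$.

Thus $O$ is a $3\times3$ grid. Consider the $2\times2$ square outside the row and column of $x$. It consists of two out-neighbours of $x$ in distinct columns and two in-neighbours in distinct rows. These two pairs must be the diagonals of the square.

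Let $u,u'$ be the two out-neighbours. Then $\{x,u'\}$ is a diagonal of the square of $u$, so $x\to u$ implies $u'\to u$. By symmetry $u\to u'$, a contradiction. ∎

## 5. The case v = 99

Take $L_1=L+\mathbb Z\,5c$. By (2), its determinant involves only 2, 3 and 5. The 5-part of its discriminant group is generated by $c$, of norm $11/5$.

The 2-part of its class is nonzero. Otherwise, take a characteristic vector $\chi$ of an overlattice of odd determinant. Its values are odd, so $5t$ is odd and $\sigma\equiv99\pmod8$. Its norm is even because the rank is 22. But $5\sigma=60\chi^2+3(5t)^2$ then reads $7\equiv3\pmod8$.

We may therefore take $W$ to be $\langle2,5\rangle$, $\langle6,5\rangle$, $\langle3,30\rangle$ or $\langle30\rangle$. None of their duals represents 1.

Let $w$ be the last basis vector of $W$, and $w_1$ the other one if it exists. The 5-parts must be glued in $U$. So, after choosing the sign of $w$, we have $g=c+2w/5\in U$. Its norm is 3 or 7. For a vector $z$ put $i=10t$, $\eta=(z,w)$ and $\xi=(z,w_1)$. Since $10(z,g)=i+4\eta$,
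$$i+4\eta\equiv0\pmod{10}\ \text{ on }U,\qquad i+4\eta\equiv5\pmod{10}\ \text{ on Sh}.\tag{9}$$

Let $y\in L_1^*$ have $y_0^2\le2$. Change its sign and add a multiple of $c$ so that $j=5t(y)\in\{0,\dots,5\}$. By (1),
$$D:=66(2-y_0^2)=132-11\delta-\tfrac92j(11-j).$$
Lemma 1 leaves only these possibilities:

| $j$ | 0 | 1 | 2 | 3 | 4 |
|---|---|---|---|---|---|
| $D$ | 0, 11, 22, 132 | 10 | 7, 51 | 2, 13, 24 | 6 |

In particular $U$ has no vector of norm 1. Also $S^\circ=\emptyset$, since $U$ is odd and $N\le24$.

Apply the table to $y=z'$ for $z\in R$, and to $y=c/2-z'$ for $z\in S$. In both cases $2j\equiv\pm i\pmod{11}$, and
$$F:=60(z''^2+2-z^2)=(10D-3i^2)/11\ge0.$$
The possibilities are:

| $\lvert i\rvert$ | 0 | 2 | 3 | 4 | 5 | 6 | 7 | 11 |
|---|---|---|---|---|---|---|---|---|
| $F$ | 0, 10, 20, 120 | 8 | 3 | 2, 42 | 5, 15 | 2, 12 | 33 | 87 |

Even $i$ belong to $R$ and odd $i$ to $S$. When $N=24$, Lemma 4 gives
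$$|S|=|R|+48,\qquad Q_S+2Q_R=|R|/4+4.\tag{10}$$

**W = ⟨2,5⟩ or ⟨6,5⟩.** Here $F=30\xi^2+12\eta^2$ or $F=10\xi^2+12\eta^2$. By (9) and the table, $i=6\eta$ on $R\cup S$, except possibly for
$$(i,\eta)=\pm(4,-1),\ \pm(7,-\tfrac12),\qquad\text{with } w_1^2=2,\ \xi=\pm1.$$
The vector $u=c-3w/5$ has norm 4, and $(z,u)=(i-6\eta)/10$. So on $R\cup S$ we have $(z,u)^2/u^2\le\frac12(z,w_1)^2/w_1^2$. This contradicts (10).

**W = ⟨3,30⟩.** Here $F=20\xi^2+2\eta^2$. All of $S$ has $(\xi,\eta)=(\pm\frac12,0)$. A root has either $(\xi,\eta)=(\pm1,0)$, or $\xi=0$ and $|\eta|\le2$. Evaluating (10) at $w_1$ shows that $|R|/4$ roots are of the first kind. Evaluating at $w$ then gives
$$|R|/4+4\le2\cdot\tfrac34|R|\cdot\tfrac4{30}=|R|/5,$$
which is false.

**W = ⟨30⟩.** Here $N=23$, and $g$ is characteristic of norm 7 in $(L_1\perp W)+\mathbb Zg$. By Lemma 3 with $K_0=A_6\perp E_8^2$, we can choose $U$ with $g$ characteristic.

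On $S$ we have $F=2\eta^2+15$. So $S$ consists of $\pm g/2$, of $a$ pairs with $(i,\eta)=\pm(5,0)$, and of $b$ pairs with $(i,\eta)=\pm(7,-3)$. Every root $\alpha$ is orthogonal to $g$, because $(\alpha,g)=2$ would give a vector $g/2-\alpha\in S$ outside this list.

Identity (4) reads $Q_S+Q_R=|S|/4$. At $g$ it gives $a+b=7$, so $Q_S+Q_R=4$. Its bilinear form at $(g,w)$ gives $3b+42=48$, so $b=2$.

Let $s_1,s_2$ be the two vectors with $(i,\eta)=(7,-3)$. Both $c/2-s_1$ and $c/2-s_2$ are binary with 18 ones. So $\alpha=s_1-s_2\in U\cap g^\perp$ has even norm and satisfies $12\alpha^2=\sigma(\alpha)\le36$. Hence $\alpha$ is a root. But $\pm\alpha,\pm s_1,\pm s_2$ already contribute 12 to $(Q_S+Q_R)(\alpha)=8$. ∎

## 6. The cases v = 162 and v = 196

### v = 162

Take $L_1=L+\mathbb Z\,2c$. By (2) we can take $W\in\mathcal W$, so $N=24+\ell$.

Shadow vectors have $t\in\frac14+\frac12\mathbb Z$. So (1) and (6) show that $18s'^2$ is an odd integer. Hence $18s''^2\equiv1+\ell/2\pmod2$. Each summand $\langle3\rangle$ of $W$ contributes $\frac32$ modulo 2 to $18s''^2$, and the other summands contribute integers. This leaves only $W=\langle3\rangle$ and $W=A_2$.

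Let $0\ne y\in L_1^*$ have $y^2\le2$ and $t\ge0$. Since $\delta\ge0$ and $t^2\le2c^2$, we have $t\in\{0,\frac12\}$. Lemma 2 excludes $t=0$. For $t=\frac12$ we have $\delta=9y^2-15\le3$, and Lemma 1(a) forces $\delta=0$. So $U$ has no vector of norm 1, and every root outside $W$ has $|t|=\frac12$ and $z''^2=\frac13$.

Now let $s\in\mathrm{Sh}$ have $s^2\le\frac52$ and $t>0$, so that $t\le\frac94$. For $t=\frac74$ or $\frac94$ we get $\delta(s-c/2)<0$. For $t=\frac54$, the vector $s-c/2$ has $t=\frac18$ and $\delta\le12$, contrary to Lemma 1. The remaining possibilities are
$$t=\tfrac14,\ \ s'^2=\tfrac{13}6+\tfrac\varepsilon9;\qquad\qquad t=\tfrac34,\ \ s'^2=\tfrac32+\tfrac\varepsilon9.$$
In the second case, Lemma 1(a) gives $\varepsilon=0$ or $\varepsilon\ge7$. In particular $S^\circ=\emptyset$.

If $W=A_2$, then $s''^2\in\{0,\frac23,2\}$ on $S$, and only $s''=0$ is compatible with this list. Also $|R|=6$. Now (3) gives $|S|=648$, while (4) evaluated in $W$ gives $|S|=576$.

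If $W=\langle3\rangle$, then $(|t|,s''^2)$ is $(\frac14,\frac1{12})$ or $(\frac34,\frac34)$ on $S$. So $z''^2=3t^2/c^2$ on all of $R\cup S$. This contradicts $Q_S+4Q_R=|S|/4-32>0$. ∎

### v = 196

Take $L_1=L$. By (2), $3c\in L$ and $21L^*\subseteq L$.

The minimum of $L^*$ exceeds 2. Indeed, if $y^2\le2$ and $t\ge0$, then $\delta\ge0$ forces $t\in\{0,\frac13\}$. For $t=0$, Lemma 2 gives $y=0$. For $t=\frac13$ we have $\delta<10$. But there is no 28-clique in dimension 25, so Lemma 1 gives
$$\delta(y)\ge10\qquad\text{for all }y\in L^*\text{ with }t=\tfrac13.\tag{11}$$

Equality in (11) is also impossible. In that case, Lemma 1 makes $P^-$ a 10-clique orthogonal to the 38 vectors of $P^+$, with $d_+=10$. The Gram matrix of $P^+$ then has rank at most 15 and has an eigenvalue 30. Its other eigenvalues have sum 84 and sum of squares 468. This contradicts Cauchy–Schwarz, since $84^2>14\cdot468$.

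Choose $a,b$ so that $L\perp\langle3\rangle^a\perp\langle7\rangle^b$ has class zero. This lattice has odd determinant and a characteristic vector of norm $21+3a+7b$. That vector remains characteristic in a unimodular overlattice, which has rank $25+a+b$. Comparing modulo 8 gives $a-b\equiv2\pmod4$. The four possible classes are represented by
$$W=\langle21\rangle,\qquad\langle7,7\rangle,\qquad\langle3,3\rangle,\qquad\begin{pmatrix}5&2\\2&5\end{pmatrix}.$$
Their duals represent neither 1 nor 2, so $U$ has minimum 3.

The last two lattices have a characteristic vector $w$ of norm 6 with $w/3\in W^*$. For these we choose $U$ to contain $c+w/3$. This vector is characteristic of norm 3, so $S^\circ\ne\emptyset$.

Let $s\in\mathrm{Sh}$ have $s^2\le\frac{11}4$. Then $6t$ is odd. We claim that $t\ge\frac76$ forces $s'=c/2$. For $t>\frac76$, the vector $s'-c/2\in L^*$ would be nonzero of norm less than 2. For $t=\frac76$ it is orthogonal to $c$ and has even $\sigma\le44$. Lemma 2 excludes $0<\sigma\le42$. Lemma 1(d) excludes $\sigma=44$, since $4\cdot44/7>24$.

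By (6), vectors with $|t|\le\frac56$ have norm greater than 1. So all vectors in $S^\circ$ have $s'=\pm c/2$ and $s''^2=\frac16$, and they occur only for $N=27$.

Put $|S^\circ|=2m$, and let $n_i$ count the vectors in $S$ with $6t=i$. Evaluating (4) at $c$ and using (3) gives
$$n_1-2n_5-5n_7=\begin{cases}36&(N=26),\\48+120m&(N=27).\end{cases}\tag{12}$$

Among the vectors in $S$ with $t=\frac16$, exactly $196m$ have the form $s^\circ-x$ with $s^\circ\in S^\circ$. For the others, the only possible value besides $\pm\frac12$ is $\frac32$. Any other value would make $s\pm x$ a shadow vector excluded above. In the same way, vectors in $S$ with $t=-\frac56$ have only the values $\pm\frac12$ and $-\frac32$.

The map $(s,x)\mapsto(s-x,x)$ is a bijection between these occurrences of $\frac32$ and $-\frac32$. It raises $\varepsilon$ by 9. Let $A_j$ count the vectors with $t=\frac16$ and $\varepsilon=j$ that are not of the form $s^\circ-x$. Let $C_j$ count those with $t=-\frac56$ and $\varepsilon=j+9$. Then
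$$jA_j=(j+9)C_j.\tag{13}$$
By (6), only $j\le4$ occurs. The strict form of (11) gives $C_j=0$ for $j\le1$.

If $m\ge1$, then $n_1\ge196m+2n_5$. The vectors counted by $n_7$ have their components $s''$ on a circle of squared radius $\frac{13}6$, at squared distances at least 3. Hence $n_7\le5$. Now (12) gives $76m\le73$, which is false.

This leaves $W=\langle21\rangle$ and $W=\langle7,7\rangle$. The possible values of $s''^2$ give $m=n_7=0$. By (6), they give $j\in\{1,2\}$ for the first lattice and $j\in\{1,4\}$ for the second. So (13) yields $n_1=\frac{11}2n_5$ or $n_1=\frac{13}4n_5$, respectively. Equation (12) becomes $7n_5=72$ or $5n_5=192$. Both are impossible. ∎

## 7. The remaining cases

We now adjoin a vector $g=c+e$ of norm 2 or 3, where $e\perp E$. The lattice $L_1$ will contain $L+\mathbb Zg$ and have the same span. Put $T=(z,g)$ and $\beta=n/e^2$. Equations (1) and (2) give
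$$\sigma=nz'^2+\mu t^2-\beta(T-t)^2,\tag{14}$$
$$\kappa e,\ \mu e\in L_1,\qquad nz-\bigl(\beta T-(\beta-\mu)t\bigr)e\in L_1\ \text{ for }z\in L_1^*.\tag{15}$$
In every case $\beta\ge\mu$. For $v=261$ we have $e=0$; then $t=T$, and the term with $\beta$ is omitted.

Call a vector *admissible* if it lies in $U\cup(g/2+\mathrm{Sh})$. Admissible vectors have integer values and integer $T$.

### v = 105 and v = 154

Take $g^2=2$.

For $v=105$ we have $e^2=1/11$ and $\beta=143$. Take $L_1=L+\mathbb Zg$, of rank 22. By (15), $13L_1^*\subseteq L_1$. So we may take
$$W\in\{0,\ \langle13\rangle,\ B,\ B\perp\langle13\rangle\},\qquad B=\begin{pmatrix}2&1\\1&7\end{pmatrix}.$$
If $W=0$, then $L_1$ has odd index in $U$, so $g$ is characteristic in $U$. This is impossible because $2\not\equiv22\pmod8$.

For $v=154$ we have $e^2=1/6$ and $\beta=108$. Take $L_1=L+\mathbb Zg+\mathbb Z\,6e$, of rank 23. By (15) we may take $W\in\mathcal W$. If $W=\langle2,3,3\rangle$, then $T$, $6t$ and $18s'^2$ are integers for every shadow vector. By (14), $\sigma$ is an integer, contrary to (6).

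Thus $23\le N\le25$ in both cases. We need two observations.

**(i)** A vector with $T=0$ and values in $\frac12+\mathbb Z$ has norm at least $v/(4n)>2$. This follows from (14).

**(ii)** An admissible vector with $T=0$ and $z'^2\le2-4/n$ has $z'=0$. To see this, assume $z'\ne0$ and $t\ge0$. If $z$ is binary, then $nz'^2\ge\kappa/3+(\beta-\mu)/9\ge2n$, which is false. Otherwise Lemma 1 forces $t=0$ and $\sigma=2n-4$. Then $P^\pm$ are mutually orthogonal cliques, giving $2n-4>f+1$ linearly independent vectors.

Applying (i) to $z-g/2$ shows that no $z\in U$ of norm at most 2 has $T=1$. The duals of our lattices $W$ do not represent 1, so (ii) shows that $U$ has no vector of norm 1. The only roots with $T\ne0$ are $\pm g$. By (i), $S^\circ=\emptyset$ and $|T|\le1$ on $S$.

Let $n_i$ count the vectors in $S$ with $|T|=i$. Evaluating (4) at $g$ gives
$$n_0-n_1=2^{N-19}(N-22)>0.$$
By (i), this forces $N=25$. Then $n_0-n_1=192$, while (3) gives $n_0+n_1\ge200$. So some $s\in S$ has $T=1$, and $s-g/2$ has norm $\frac74$.

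For $v=154$, observation (ii) gives $s''^2=\frac74$. But for $W=\langle2,3\rangle$, $\langle3,3\rangle$ or $A_2$, the number $12s''^2$ has the form $6a^2+b^2$, $a^2+b^2$ or $8a$, respectively. None of these equals 21.

For $v=105$, we have $52s''^2=26a^2+2b^2+d^2$ with $a+b$ and $d$ odd. Thus $s''^2\ge\frac3{52}$. Since $\frac74-\frac3{52}=2-\frac4{13}$, observation (ii) again gives $s''^2=\frac74$. But $26a^2+2b^2+d^2=91$ has no solution with these parities. ∎

### v = 232, 261, 288 and 300

Take $g^2=3$ and $L_1=L+\mathbb Zg$. For $v=300$, also adjoin the root $2e$. Let $U\supseteq L_1$ be any unimodular lattice with $\ell\le3$, and put $W=U\cap L_1^\perp$.

An admissible vector with $T=1$ has $\delta\ge0$, so (14) gives
$$nz'^2\ge\kappa t-\mu t^2+\beta(1-t)^2.$$
Minimizing over $t$ (or putting $t=1$ when $v=261$) gives the last column below.

| $v$ | $e^2$ | $\beta$ | rank of $L_1$ | lower bound on $z^2$ for $T=1$ |
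|---|---|---|---|---|
| 232 | 1/10 | 220 | 30 | 29/11 |
| 261 | 0 | – | 30 | 11/4 |
| 288 | 1/3 | 84 | 29 | 101/42 |
| 300 | 1/2 | 60 | 28 | 2, attained only by $2e$ |

An admissible vector with $T=0$ and $z^2\le2$ has $z'=0$. Otherwise, by Lemmas 1 and 2, we may assume that it is binary with $t\ge\frac13$ and
$$\kappa t+(\beta-\mu)t^2\le2n.$$
For $v=232$ the inequality fails. For $v=261$ we have $t=T=0$. For $v=288$ we have $6t\in\mathbb Z$, which forces $t=\frac13$ and a 36-clique in dimension 28. For $v=300$ we have $4t\in\mathbb Z$ because $2e\in U$, and the inequality fails for $t\ge\frac12$.

So vectors of norm 1 in $U$ are orthogonal to $L_1$. We split them off and assume there are none. A root $\alpha$ with $T=2$ would make $g-\alpha$ a vector of norm 1. Hence all roots lie in $W$, apart from $\pm2e$ when $v=300$.

No shadow vector $s$ of norm at most $(N-24)/4$ has $T=\frac12$. Indeed, $g/2-s$ would have $T=1$ and norm at most $(N-23)/4$. By the table, this forces $v=300$ and $g/2-s=2e$. Then $g/2\in\mathrm{Sh}$, which is impossible since $(g,2e)$ is odd. Replacing $s$ by $g-s$ also excludes $T=\frac52$.

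Thus Lemma 4 applies, and $S^\circ$ consists of pairs $\pm(g/2+y)$ with $y\perp L_1$ and $y^2=(N-27)/4\le\frac32$. The vectors $y$ are at squared distance at least 2 from each other. So their number, and also the number of roots in $W$, is at most the kissing number $\tau_\ell=0,2,6,12$ for $\ell=0,1,2,3$.

Evaluate (5) at the unit vector in the direction of $c$. Keeping only $\pm g$ and the vectors $\pm x$ in $U_3$ gives
$$2\kappa+2c^2\le h_N+2|R|+2^{33-N}(c^2-1)|S^\circ|.\tag{16}$$

- For $v=232$ and $261$, the right side is at most $152,156,156,152$ for $\ell=0,1,2,3$. The left side exceeds 160.
- For $v=288$, the right side is at most $192,210,212,200$. The left side exceeds 216.
- For $v=300$, we have $S^\circ=\emptyset$, since $(g/2+y,2e)\notin\mathbb Z$. The right side is at most $244,200,168,148$. The left side is 245.

Each case contradicts (16). ∎

### v = 225

Take $g^2=3$, so that $e^2=8/11$ and $\beta=\mu=33$. Let $L_1=L+\mathbb Zg+\mathbb Z\,11c$. By (15) we may take $W\in\mathcal W$, so $N=26+\ell$.

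For admissible $z$, the number $j=11t$ is an integer and $24z'^2$ is an even integer. Also
$$\sigma=24z'^2-33T^2+6jT,\qquad \sum_x(z,x)=9j.$$
Hence $j\equiv T\pmod2$.

**Short vectors.** Let $z$ be admissible with $z^2\le2$ and $z'\ne0$.

Suppose $T=0$. By Lemmas 1 and 2, up to sign $z$ is binary with $j=4$. Then $|P^+|=36$ and $H$ is a union of at most twelve cycles. The Gram matrix $J+2I-A_H$ of $P^+$ has rank at least 25, so $P^+$ spans $E$. Its row sums are 36, so $\sum_{P^+}x=36c$. Taking the inner product with $c$ gives $c^2=1$, which is false.

Suppose $T=1$. Then $9|j|\le\sigma\le15+6j$. Lemma 1 forces $z$ to be binary with $j=5$ and $z'^2=2$. There is at most one such root $\alpha$ in $U$. Indeed, the difference of two would have $T=0$, even norm and $\sigma\le90$, and so would be a root of the kind just excluded.

The case $T=2$ is excluded by considering $g-z$.

So $U$ has no vector of norm 1. Its roots are $r\le\tau_\ell$ roots orthogonal to $L_1$, together with $a\le1$ pairs $\pm\alpha$. The set $S^\circ$ consists of $m$ pairs $\pm(g/2+y)$, where $y\perp L_1$ and $2y\in U$ has norm $N-27$. Thus $m=0$ for $N=26$ and $28$, while $m\le1$ for $N=27$ and $m\le2$ for $N=29$.

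**A first moment.** Put $b=(11c-7g)/4$ and $\phi(z)=(z,b)$. Then $b^2=\frac92$, $\phi(g)=\phi(x)=1$ and $\phi(\alpha)=-\frac12$.

Let $X$ be the set of vectors in $U_3$ with $T=1$ that are not vertices. The vectors in $U_3$ with $T\ge2$ are $g$ and, if $a=1$, the vector $g-\alpha$. The bilinear form of (5) at $(g,b)$ gives
$$225+\sum_X\phi=\tfrac12h_N-3+r+(35-N)a+2^{34-N}m.\tag{17}$$

We claim that
$$\sum_X\phi^2\le\tfrac32\sum_X\phi.\tag{18}$$
Every $z\in X$ has values in $\{0,\pm1\}$, since a value $\pm2$ would give an excluded root $x\mp z$. The number of values $-1$ is
$$\delta=9-6\phi-12z''^2.$$

If $\delta=0$, then $\phi\le\frac32$. In this case $j$ is odd and at least 5 by Lemma 1(c). The value $j=5$ would need $z''^2=1$, which is impossible. So $\phi=(j-7)/4\ge0$, and $z$ satisfies (18) on its own.

If $\delta>0$, give each pair $(z,x)$ with $(z,x)=-1$ the weight $1/\delta(z)$. The map $(z,x)\mapsto(g-x-z,x)$ is an involution on these pairs. It negates $\phi$ and replaces $\delta$ by $\delta^*=\delta+12\phi$. An orbit contributes $12\phi^2/(\delta\delta^*)$ to $\sum\phi$, and $(\delta+\delta^*)\phi^2/(\delta\delta^*)$ to $\sum\phi^2$. Since $\delta+\delta^*\le18$, this proves (18).

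By (18), the left side of (17) is at least 225. The right side is at most 186 unless $N=27$ and $m=1$.

In that last case $g$ is characteristic, so $a=0$ and every vector in $U_3$ has odd $T$. Equation (17) gives $\sum_X\phi=48+r$. Evaluating (5) at $b$ gives $\sum_X\phi^2=216+\frac92r$. This contradicts (18) and completes the proof of the theorem. ∎
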